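\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Remark}[equation]{Remark}

\def\HH{\mathscr{H}}
\def\KK{\mathscr{K}}
\def\FF{\mathcal{F}}
\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}

\title[Projective Hilbert modules]{Projective Hilbert modules and a reverse
reproducing kernel thesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a Hilbert module over the disk algebra is projective exactly when
it is similar to the direct sum of a unitary operator and a shift of finite
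multiplicity. We also prove a reverse reproducing kernel thesis for maps into
the Hardy module, and extend the eigenvector criterion for similarity to the
shift from contractions to polynomially bounded operators.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with operators $T$ on a complex Hilbert space $\HH$
which are \emph{polynomially bounded}, that is,
$$\|p(T)\|\le M\|p\|_\infty$$
for every polynomial $p$. Here $\|\cdot\|_\infty$ is the supremum norm on the
open unit disk $\D$. The inequality extends to the disk algebra $A$, and $\HH$
is then called a \emph{Hilbert module} with bound $M$ \cite{DP}. A \emph{module
map} is a bounded operator which intertwines the operators of two such modules.
The basic example is the Hardy space $H^2_n$ of $\C^n$-valued functions with the
shift $S_n$; we drop the index when $n=1$. Every contraction defines a Hilbert
module, but Pisier \cite{Pi} found a polynomially bounded operator which is not
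similar to a contraction. Dilation theory, the usual tool for lifting problems,
is therefore unavailable in general.

\begin{Definition}\label{D:proj}
A Hilbert module $\HH$ is \emph{projective} if, whenever $Q:\KK_1\to\KK_2$ is a
surjective module map and $R:\HH\to\KK_2$ is a module map, there is a module map
$W:\HH\to\KK_1$ with $QW=R$.
\end{Definition}

The problem of identifying the projective modules goes back to Douglas and
Paulsen \cite{DP}. Our first result solves it.

\begin{Theorem}\label{T:proj}
For a Hilbert module $\HH$ with operator $T$, the following are equivalent:
\begin{enumerate}
\item The module $\HH$ is projective;
\item The operator $T$ is similar to $U\oplus S_n$, where $U$ is unitary and $n$
is finite. Either summand may be absent.
\end{enumerate}
\end{Theorem}

Here is what was known. Carlson, Clark, Foias and Williams \cite{CCFW} proved
that unitary modules are projective, and that isometric modules are projective
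within the smaller category of modules similar to contractive ones. A
contractive projective module must be similar to an isometric one (see
\cite{CCFW,Fe}), and Pisier's example shows that the shift of infinite
multiplicity is not projective. This left two questions: whether a shift of
finite multiplicity, in particular $H^2$ itself, is projective, and whether a
projective module can fail to be similar to a contractive one. For work on these
questions see \cite{CC,Cl1,Cl2}. The first is recorded as open in \cite{Cl1},
and we know of no later answer to either.

For $H^2_n$ much more is true, since surjectivity need only be checked on the
reproducing kernels $k_\lambda(z)=(1-\overline\lambda z)^{-1}$.

\begin{Theorem}\label{T:kernel}
Let $\HH$ be a Hilbert module, $n$ finite, and $J:\HH\to H^2_n$ a module map.
The following are equivalent:
\begin{enumerate}
\item There is a module map $Y:H^2_n\to\HH$ with $JY=I$;
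\item The map $J$ is onto, that is, $\|f\|_2\lesssim\|J^*f\|$ for $f\in H^2_n$;
\item We have $\|k_\lambda e\|_2\lesssim\|J^*(k_\lambda e)\|$ for
$\lambda\in\D$ and $e\in\C^n$.
\end{enumerate}
\end{Theorem}

The implication (3) $\Rightarrow$ (2) is a reverse reproducing kernel thesis, in
the terminology of \cite{BFGHR}. For contractive modules the theorem reduces, by
dilation, to the matrix corona theorem \cite[Appendix 3]{Ni1}.

The same method settles a similarity problem. To state it we need a way of
recording analytic families of eigenvectors of $T^*$.

\begin{Definition}
An \emph{evaluation of rank $n$} on $\HH$ is an analytic function $E$ on $\D$
whose values are bounded operators from $\HH$ to $\C^n$ satisfying
$E(\lambda)T=\lambda E(\lambda)$. It is \emph{complete} if the vectors
$E(\lambda)^*e$, with $\lambda\in\D$ and $e\in\C^n$, span a dense subspace. Its
\emph{normalized Gram matrix} is
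$$G(\lambda):=(1-|\lambda|^2)E(\lambda)E(\lambda)^*.$$
\end{Definition}

\begin{Theorem}\label{T:sim}
Let $T$ be polynomially bounded on $\HH$ and let $n$ be finite. The following
are equivalent:
\begin{enumerate}
\item The operator $T$ is similar to $S_n$;
\item There is a complete evaluation of rank $n$ on $\HH$ such that
$$0<\inf_{\D}\det G\le\sup_{\D}\det G<\infty.$$
\end{enumerate}
\end{Theorem}

For contractions, criteria of this kind are due to M.~Uchiyama \cite{MU} and to
Kwon and Treil \cite{KT}. Gamal' \cite{Ga} showed that the criterion fails for
power bounded operators, already when $n=1$, and asked whether it holds for
polynomially bounded ones. Theorem~\ref{T:sim} answers her question.

We will also see that Pisier's phenomenon cannot occur in an extension with
finite defect.

\begin{Corollary}\label{C:defect}
Suppose that
$$T=\begin{pmatrix}T_0&\Gamma\\0&T_1\end{pmatrix}$$
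is polynomially bounded, that $T_0$ and $T_1$ are contractions, and that
$I-T_1T_1^*$ has finite rank. Then $T$ is similar to a contraction.
\end{Corollary}

The case where $T_0=S^*$, $T_1=S$ and $\Gamma$ is a Hankel operator is a theorem
of Aleksandrov and Peller \cite{AP}, which completed work of Bourgain \cite{Bo2}.

Our use of balayage is suggested by the study of reverse Carleson measures for
de Branges--Rovnyak spaces by Blandign\`eres, Fricain, Gaunard, Hartmann and Ross
\cite{BFGHR}, which builds on a balayage argument from \cite{HMNOC}. There a
kernel inequality is integrated over part of the disk and moved to the circle by
Fubini's theorem. Only an absolutely continuous weight survives, and division by
an outer function $a$ then places the function to be estimated in a
contractively contained space $aH^2$. In our setting no measure is given in
advance. A theorem of Bourgain supplies one for each vector, and division by an
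outer function produces a contractive image of $H^2$ in $\HH$ which is large at
one prescribed point of $\D$ (Lemmas~\ref{L:factor} and \ref{L:local}). Balayage
is then used to glue these images together (Proposition~\ref{P:sweep}).

\section{Some reminders about Hilbert modules}

We write $m$ for normalized Lebesgue measure on the unit circle $\T$,
$\kappa_\lambda=k_\lambda/\|k_\lambda\|_2$ for the normalized kernel, and
$P_\lambda=|\kappa_\lambda|^2$ for the Poisson kernel on $\T$.

A module $\HH$ is projective as soon as every module map onto $\HH$ has a right
inverse which is a module map. Indeed, with $Q$ and $R$ as in
Definition~\ref{D:proj}, the pairs $(y,x)$ with $Qy=Rx$ form a closed submodule
of $\KK_1\oplus\HH$. The second coordinate maps it onto $\HH$, and the first
coordinate of a right inverse is the required $W$. Projectivity passes to similar
modules, to finite direct sums and to direct summands.

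Bourgain \cite{Bo1} proved that every bounded operator from $A$ to a Hilbert
space is $2$-summing. Combined with Pietsch's domination theorem, this reads as
follows (see also \cite[III.F and III.I]{Wo}).

\begin{Theorem}[Bourgain]
There is an absolute constant $\beta\ge1$ with the following property. For every
bounded operator $R$ from $A$ to a Hilbert space there is a positive measure
$\mu$ on $\T$ such that $\mu(\T)\le\beta^2\|R\|^2$ and
$\|R\phi\|^2\le\int|\phi|^2\,d\mu$ for $\phi\in A$.
\end{Theorem}

Thus, if $\HH$ has bound $M\ge1$ and $x\in\HH$, there is a measure $\mu$ with
\begin{equation}\label{E:dom}
\|\phi(T)x\|^2\le\int_\T|\phi|^2\,d\mu\quad(\phi\in A),\qquad
\mu(\T)\le\beta^2M^2\|x\|^2.
\end{equation}
Summing over finitely many $\phi_j\in A$ gives the well-known estimate
\begin{equation}\label{E:col}
\sum_j\|\phi_j(T)x\|^2\le\beta^2M^2\Big\|\sum_j|\phi_j|^2\Big\|_\infty\|x\|^2.
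\end{equation}
The operator $T^*$ is polynomially bounded with the same $M$. Applying
\eqref{E:col} to it and taking adjoints, we get
\begin{equation}\label{E:row}
\Big\|\sum_j\phi_j(T)x_j\Big\|^2\le
\beta^2M^2\Big\|\sum_j|\phi_j|^2\Big\|_\infty\sum_j\|x_j\|^2.
\end{equation}

Let $P^2(\mu)$ be the closure of $A$ in $L^2(\mu)$. Suppose that
$d\mu=w\,dm+d\mu_s$, with $\mu_s$ singular and $\log w$ integrable, and let $g$
be outer with $|g|^2=w$. The theorems of Szeg\H{o}--Kolmogorov and Beurling
\cite[Part A]{Ni2} give
\begin{equation}\label{E:szego}
P^2(\mu)=g^{-1}H^2\oplus L^2(\mu_s).
\end{equation}

For a finitely supported positive measure $\nu$ on $\D$, let $\|\nu\|_*$ be the
best constant in $\int|h|^2\,d\nu\le\|\nu\|_*\|h\|_2^2$, $h\in H^2$. By Carleson's
embedding theorem \cite{Gar}, there is an absolute constant $C_0$ such that
\begin{equation}\label{E:carleson}
\|\nu\|_*\le C_0\sup_{\lambda\in\D}\int|\kappa_\lambda|^2\,d\nu.
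\end{equation}
We use the corona theorem in the form due to Rosenblum \cite{Ro} and Tolokonnikov
\cite{To}.

\begin{Theorem}[Rosenblum, Tolokonnikov]\label{T:corona}
If $f_1,\dots,f_N\in H^\infty$ and $0<\varepsilon\le\sum|f_j|^2\le1$ on $\D$,
then there are $v_j\in H^\infty$ with $\sum f_jv_j=1$ and
$\sum|v_j|^2\le C(\varepsilon)$, where $C(\varepsilon)$ does not depend on $N$.
\end{Theorem}

Finally we recall an observation of Sz.-Nagy. If
$c\|x\|\le\|T^kx\|\le M\|x\|$ for some $c>0$, all $x$ and all $k\ge0$, then $T$ is
similar to an isometry: a Banach limit of $\langle T^kx,T^ky\rangle$ is an
equivalent inner product which $T$ preserves.

\section{A first observation about maps onto $H^2$}

From now on $\gamma:=2\beta^2M^2$. Up to a part which no evaluation can see,
every vector lies in a contractive image of $H^2$. The use of Bourgain's theorem
to build intertwining maps of this kind appears in Bercovici and Prunaru
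\cite{BP}.

\begin{Lemma}\label{L:factor}
Let $\HH$ be a Hilbert module with bound $M$ and let $x\in\HH$. There are
$g\in H^2$ with $\|g\|_2^2\le\gamma\|x\|^2$ and a module map $X:H^2\to\HH$ with
$\|X\|\le1$ such that $x-Xg\in(T-\lambda)\HH$ for every $\lambda\in\D$.
\end{Lemma}

\begin{proof}
We may assume that $x\ne0$. Take $\mu$ as in \eqref{E:dom} and add
$\beta^2M^2\|x\|^2m$ to it. Then $\mu(\T)\le\gamma\|x\|^2$, and the density $w$
of $\mu$ is bounded below. Let $g$ be outer with $|g|^2=w$. The map
$\phi\mapsto\phi(T)x$ extends to a contraction $Z:P^2(\mu)\to\HH$ which
intertwines multiplication by $z$ with $T$. Using \eqref{E:szego}, put
$Xh=Z(g^{-1}h\oplus0)$. This is a contractive module map, and
$$x-Xg=Z(0\oplus1)=(T-\lambda)Z\big(0\oplus(z-\lambda)^{-1}\big).\qedhere$$
\end{proof}

If $J:\HH\to H^2$ is a module map and $Jx=1$, the lemma gives $JXh=h/g$. So $X$
is a right inverse up to an outer factor. When $J$ is onto, this factor can be
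removed by a separation argument of the type used in Maurey's factorization
theorems (see \cite[III.H]{Wo}).

\begin{Proposition}\label{P:onto}
Let $\HH$ be a Hilbert module with bound $M$ and $J:\HH\to H^2$ a module map.
Suppose that every $f\in H^2$ has a preimage of norm at most $c\|f\|_2$. Then
there is a module map $Y$ with $JY=I$ and $\|Y\|\le\beta Mc$.
\end{Proposition}

\begin{proof}
Put $B=(\beta Mc)^2$. Let $\mathcal W$ be the set of finite positive measures
$\mu$ on $\T$ for which there is an $x\in\HH$ with
$$Jx=1,\qquad\|\phi(T)x\|^2\le\int|\phi|^2\,d\mu\quad(\phi\in A).$$
This set is convex and stable under the addition of positive measures. It is also
weak-$*$ closed, because $\|x\|^2\le\mu(\T)$ allows us to pass to a weak cluster
point of the vectors $x$.

Let $\rho$ be a strictly positive trigonometric polynomial. By the Fej\'er--Riesz
theorem, $\rho=|q|^2$ with $q$ invertible in $A$. Choose $y$ with $Jy=q$ and
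$\|y\|\le c\|q\|_2$, and let $\mu_y$ be associated with $y$ by \eqref{E:dom}. The
vector $x=(1/q)(T)y$ shows that $\mu=\rho^{-1}\mu_y$ belongs to $\mathcal W$.
Moreover
\begin{equation}\label{E:test}
\int\rho\,d\mu=\mu_y(\T)\le B\int\rho\,dm.
\end{equation}

Suppose that $Bm\notin\mathcal W$. By the Hahn--Banach theorem there is a real
continuous function $\rho$ with
$\inf_{\mu\in\mathcal W}\int\rho\,d\mu>B\int\rho\,dm$. Since $\mathcal W$ is
nonempty and stable under the addition of positive measures, $\rho\ge0$. The
strict inequality persists if we replace $\rho$ by a strictly positive
trigonometric polynomial lying above $\rho$ and close enough to it. This
contradicts \eqref{E:test}. Hence $Bm\in\mathcal W$, and for the corresponding $x$
the map $\phi\mapsto\phi(T)x$ extends to the required $Y$.
\end{proof}

This already shows that $H^2$ is projective. However, the proof needs a preimage
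for every outer polynomial, and the kernel test in Theorem~\ref{T:kernel} does
not directly provide one.

\section{The main reverse kernel result}

In Theorem~\ref{T:kernel} the implications (1) $\Rightarrow$ (2) $\Rightarrow$
(3) are immediate. We prove the remaining one in a quantitative form.

\begin{Theorem}\label{T:main}
Let $\HH$ be a Hilbert module with bound $M$, and let $J:\HH\to H^2_n$ be a module
map with $\|J\|\le1$. Suppose that, for some $\delta>0$,
$$\|J^*(k_\lambda e)\|\ge\delta\|k_\lambda e\|_2,\qquad\lambda\in\D,\ e\in\C^n.$$
Then there is a module map $Y$ with $JY=I$ whose norm is bounded in terms of $M$,
$\delta$ and $n$ only.
\end{Theorem}

The proof requires some function theory. For $0<\delta<1$, call a subset $\FF$ of
the closed unit ball of $H^\infty$ a \emph{$\delta$-family} if for every $z\in\D$
some $\psi\in\FF$ satisfies $|\psi(z)|\ge\delta$. We write $C(\delta)$ for
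constants which depend only on $\delta$.

\begin{Lemma}\label{L:carleson}
Let $\FF$ be a $\delta$-family and $\nu$ a finitely supported positive measure on
$\D$. If $\big\||\psi|^2\nu\big\|_*\le1$ for every $\psi\in\FF$, then
$\|\nu\|_*\le C(\delta)$.
\end{Lemma}

\begin{proof}
Let $\omega_a(z)=(a-z)/(1-\overline az)$. It is enough to prove that
\begin{equation}\label{E:half}
\nu(\D)\le C(\delta)+\frac{\|\nu\|_*}{2C_0}.
\end{equation}
Indeed, let $\nu_\lambda$ be the image of $|\kappa_\lambda|^2\nu$ under
$\omega_\lambda$. Since $h\mapsto(h\circ\omega_\lambda)\kappa_\lambda$ is unitary
on $H^2$, we have $\|\nu_\lambda\|_*=\|\nu\|_*$, and $\nu_\lambda$ satisfies the
hypothesis for the $\delta$-family $\FF\circ\omega_\lambda$. So \eqref{E:half} for
the measures $\nu_\lambda$, together with \eqref{E:carleson}, gives
$\|\nu\|_*\le C_0C(\delta)+\|\nu\|_*/2$, and $\|\nu\|_*$ is finite.

For $a\in\D$ let $\Omega_a=\{z:|\omega_a(z)|<\delta/4\}$. If $\psi\in\FF$ and
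$|\psi(a)|\ge\delta$, then $|\psi|\ge\delta/2$ on $\Omega_a$ by the Schwarz--Pick
lemma. Also
$$|\kappa_a|^2=\frac{|1-\overline a\omega_a|^2}{1-|a|^2}\ge\frac1{2(1-|a|^2)}
\quad\text{on }\Omega_a.$$
Testing the hypothesis on $\kappa_a$, we find
\begin{equation}\label{E:disc}
\nu(\Omega_a)\le8\delta^{-2}(1-|a|^2).
\end{equation}

Now fix $\psi\in\FF$ with $|\psi(0)|\ge\delta$, and let $(a_k)$ be its zeros,
repeated according to multiplicity. Then
$|\psi|^2=e^{-H_0}\prod|\omega_{a_k}|^2$ with $H_0\ge0$ harmonic. Put
$$H(z)=H_0(z)+\sum_k(1-|a_k|^2)\frac{1-|a_kz|^2}{|1-\overline{a_k}z|^2},
\qquad\ell=\log\delta^{-2}.$$
We have $H(0)\le\log|\psi(0)|^{-2}\le\ell$, so $H$ is a nonnegative harmonic
function. The $k$th term of the sum is at least $1-|\omega_{a_k}(z)|^2$. Since
$\log(1/s)\le(1-s)/s$ for $0<s\le1$, it follows that
$$|\psi|^2\ge\exp(-16\delta^{-2}H)\quad\text{outside }
\Omega:=\bigcup_k\Omega_{a_k}.$$
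Let $t=16C_0\ell$. By \eqref{E:disc} and the inequality $\int|\psi|^2\,d\nu\le1$,
$$\nu(\Omega)\le8\delta^{-2}\ell,\qquad
\nu(\{H\le t\}\setminus\Omega)\le\exp(16\delta^{-2}t).$$
For the remaining set, let $f$ be analytic with $|f|=e^{-H/t}$ and $f(0)>0$. Then
$\|1-f\|_2^2\le2(1-f(0))\le2\ell/t$, while $|1-f|>1/2$ on $\{H>t\}$. Therefore
$$\nu(\{H>t\})\le\frac{8\ell}{t}\|\nu\|_*=\frac{\|\nu\|_*}{2C_0}.$$
Adding the three estimates gives \eqref{E:half}.
\end{proof}

The next proposition is the balayage step.

\begin{Proposition}\label{P:sweep}
Let $\{\psi_1,\dots,\psi_N\}$ be a $\delta$-family. There are
$u_1,\dots,u_N\in H^\infty$ such that, on $\D$,
$$\sum_j|u_j|^2\le1,\qquad\sum_j|u_j\psi_j|^2\ge\frac1{C(\delta)},$$
where $C(\delta)$ is the constant of Lemma~\ref{L:carleson}.
\end{Proposition}

\begin{proof}
Let $\mathcal U$ be the set of $N$-tuples $u$ of analytic functions with
$\sum|u_j|^2\le1$. It is compact for locally uniform convergence. Write
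$F_u=\sum|u_j\psi_j|^2$. For $f,g\in H^\infty$, let $f\vee g$ be the outer
function with $|f\vee g|^2=|f|^2+|g|^2$ on $\T$, and put $0\vee0=0$. By Smirnov's
maximum principle, $|f\vee g|^2\ge|f|^2+|g|^2$ on $\D$.

Let $\tau$ be a finitely supported probability measure on $\D$. Choose
$u\in\mathcal U$ which maximizes $\int F_u\,d\tau$, and call the maximum $V$.
Constant tuples show that $V>0$. We claim that $V\ge1/C(\delta)$.

Fix $k$ and $h\in H^\infty$. For small $t>0$, let $a_t$ be the outer function with
$|a_t|^2+t|h|^2=1$ on $\T$. Replace $u_j$ by $a_tu_j$ for $j\ne k$, and $u_k$ by
$(a_tu_k)\vee(\sqrt t\,h)$. The new tuple belongs to $\mathcal U$, so
$$\int\big(|a_t|^2F_u+t|h\psi_k|^2\big)\,d\tau\le\int F_u\,d\tau.$$
Since $|a_t(z)|^2=1-t\int_\T|h|^2P_z\,dm+O(t^2)$, letting $t\to0$ and using
Fubini's theorem gives
\begin{equation}\label{E:bal}
\int|h\psi_k|^2\,d\tau\le\int_\T|h|^2w\,dm,\qquad
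w:=\int P_z\,F_u(z)\,d\tau(z).
\end{equation}
The balayage $w$ is continuous and strictly positive on $\T$, and
$\int w\,dm=V$. Let $b$ be outer with $|b|^2=w$, so that $b$ is invertible in
$H^\infty$, and put $\nu=|b|^{-2}\tau$. Replacing $h$ by $h/b$ in \eqref{E:bal},
we see that $\big\||\psi_k|^2\nu\big\|_*\le1$ for every $k$. By
Lemma~\ref{L:carleson},
$$1=\int|b|^2\,d\nu\le C(\delta)\|b\|_2^2=C(\delta)V,$$
which proves the claim.

Now let $\Lambda\subset\D$ be finite. Consider the set of those
$\xi\in\R^\Lambda$ for which $\xi\le F_u$ on $\Lambda$ for some $u\in\mathcal U$.
It is closed. It is convex, as one sees from the tuples
$(\sqrt s\,u_j)\vee(\sqrt{1-s}\,u_j')$. If it did not contain the constant
$1/C(\delta)$, a separating functional would have nonnegative coefficients, and
after normalization it would be a measure $\tau$ violating the claim. Thus some
$u\in\mathcal U$ satisfies $F_u\ge1/C(\delta)$ on $\Lambda$. By compactness of
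$\mathcal U$, a single $u$ works for every $\Lambda$.
\end{proof}

\begin{Corollary}\label{C:glue}
Let $\FF$ be a $\delta$-family. For each $0<r<1$ there is a finite sum
$\theta_r=\sum_ju_jv_j\psi_j$, with $\psi_j\in\FF$ and $u_j,v_j\in A$, such that
$$\sum_j|u_j|^2\le1,\qquad\sum_j|v_j|^2\le C(\delta),$$
and $\theta_r\to1$ pointwise on $\D$ as $r\to1$.
\end{Corollary}

\begin{proof}
By compactness there are $\psi_1,\dots,\psi_N\in\FF$ such that the functions
$\psi_j(rz)$ form a $(\delta/2)$-family. Proposition~\ref{P:sweep} and
Theorem~\ref{T:corona} give $U_j,V_j\in H^\infty$ with $\sum|U_j|^2\le1$,
$\sum|V_j|^2\le C(\delta)$ and $\sum U_j(z)V_j(z)\psi_j(rz)=1$. Put
$u_j(z)=U_j(rz)$ and $v_j(z)=V_j(rz)$. Then
$$|\theta_r(z)-1|\le\sum_j|u_j(z)v_j(z)|\,|\psi_j(z)-\psi_j(r^2z)|
\le C(\delta)^{1/2}\frac{1-r^2}{1-|z|^2}.\qedhere$$
\end{proof}

\begin{Remark}
Corollary~\ref{C:glue} is a form of A.~Uchiyama's corona theorem for
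$\ell^\infty$-valued data \cite{AU}, and we do not claim its statement as new. See
\cite{KR} for related results. The argument above derives it from the Hilbert
space case and makes us independent of that unpublished paper.
\end{Remark}

We return to modules. Let $E$ be an evaluation of rank $n$ on $\HH$, and write
$\widehat x(z)=E(z)x$. The \emph{symbol} of a module map $X:H^2\to\HH$ is the
$\C^n$-valued function $\psi=\widehat{X1}$. Since the polynomials are dense in
$H^2$, we have $\widehat{Xh}=h\psi$ for all $h\in H^2$. In particular, in
Lemma~\ref{L:factor},
\begin{equation}\label{E:hat}
\widehat x=g\psi.
\end{equation}

\begin{Lemma}\label{L:local}
Let $E$ be an evaluation of rank $n$ on a Hilbert module $\HH$ with bound $M$. For
contractive module maps $X_1,\dots,X_n:H^2\to\HH$ with symbols
$\psi_1,\dots,\psi_n$, put $\Delta=\det[\psi_1,\dots,\psi_n]$.
\begin{enumerate}
\item We always have $|\Delta|^2\le\det G$ on $\D$.
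\item For each $\lambda\in\D$ the maps can be chosen so that
$|\Delta(\lambda)|^2\ge\gamma^{-n}\det G(\lambda)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We have $\psi_i(z)=(1-|z|^2)^{1/2}E(z)X_i\kappa_z$. By the polar decomposition of
$E(z)$, this equals $G(z)^{1/2}\xi_i$ for some $\xi_i\in\C^n$ with $|\xi_i|\le1$.
Hadamard's inequality gives (1).

For (2) we may assume that $\det G(\lambda)>0$. Let $x_1,\dots,x_n$ be an
orthonormal basis of the range of $E(\lambda)^*$. Then
$$\det\big(E(\lambda)E(\lambda)^*\big)=
\big|\det[\widehat x_1(\lambda),\dots,\widehat x_n(\lambda)]\big|^2.$$
Apply Lemma~\ref{L:factor} to each $x_i$ to obtain $X_i$ and $g_i$. By
\eqref{E:hat} the right-hand side equals
$|\Delta(\lambda)|^2\prod|g_i(\lambda)|^2$, and
$|g_i(\lambda)|^2\le\gamma/(1-|\lambda|^2)$.
\end{proof}

As in the Fuhrmann--Vasyunin proof of the matrix corona theorem
\cite[Appendix 3]{Ni1}, determinants reduce everything to scalars. For an analytic
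$f:\D\to\C^n$, let $D_if$ be the determinant obtained from $\Delta$ by replacing
the column $\psi_i$ with $f$. Cramer's rule says that
\begin{equation}\label{E:cramer}
\sum_{i=1}^n(D_if)\,\psi_i=\Delta f.
\end{equation}

\begin{proof}[Proof of Theorem \ref{T:main}]
Use the evaluation $E(z)x=(Jx)(z)$. Since $E(\lambda)^*e=J^*(k_\lambda e)$, the
hypotheses say that $\delta^2I\le G\le I$. For each $\lambda\in\D$ choose
$X_1,\dots,X_n$ as in Lemma~\ref{L:local}(2), and call the resulting determinant
$\Delta_\lambda$. The functions $\Delta_\lambda$ form a $\delta_1$-family, with
$\delta_1=\gamma^{-n/2}\delta^n$.

The contraction $JX_i$ is multiplication by $\psi_i$, so $|\psi_i|\le1$ on $\D$.
Hence $|D_if|\le|f|$ by Hadamard's inequality. Therefore
$$Y_\lambda f:=\sum_{i=1}^nX_iD_if$$
defines a module map from $H^2_n$ to $\HH$ with $\|Y_\lambda\|\le n$. By
\eqref{E:cramer}, $JY_\lambda f=\Delta_\lambda f$.

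Let $\theta_r=\sum u_jv_j\Delta_{\lambda_j}$ be given by Corollary~\ref{C:glue},
and put
$$Z_rf=\sum_ju_j(T)\,Y_{\lambda_j}(v_jf).$$
This is a module map with $JZ_rf=\theta_rf$. By \eqref{E:row},
$$\|Z_rf\|^2\le\beta^2M^2n^2\sum_j\|v_jf\|_2^2
\le\beta^2M^2n^2C(\delta_1)\|f\|_2^2.$$
Let $Y$ be a cluster point of $Z_r$, as $r\to1$, in the weak operator topology. It
is a module map obeying the same bound. Since $\theta_r\to1$ pointwise, $JY=I$.
\end{proof}

\section{An analogous condition for similarity to the shift}

In Theorem~\ref{T:sim} only the determinant of $G$ is controlled, so the functions
$\widehat x$ need not belong to $H^2_n$. The determinants $D_i\widehat x$ do belong
to $H^2$, and this is enough.

\begin{proof}[Proof of Theorem \ref{T:sim}]
If $J:\HH\to H^2_n$ is an invertible module map, then $E(z)x=(Jx)(z)$ satisfies
(2). Conversely, assume (2). After multiplying $E$ by a constant we have
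$0<\varepsilon\le\det G\le1$. For each $\lambda$ choose $X_1,\dots,X_n$ and
$\Delta_\lambda$ as in Lemma~\ref{L:local}(2). The functions $\Delta_\lambda$ form
a $\delta$-family, with $\delta=\gamma^{-n/2}\varepsilon^{1/2}$.

Let $x\in\HH$ and write $\widehat x=g\psi$ as in \eqref{E:hat}. By
Lemma~\ref{L:local}(1), $|D_i\psi|\le1$. Hence $|D_i\widehat x|\le|g|$ and
$\|D_i\widehat x\|_2^2\le\gamma\|x\|^2$. Replacing $x$ by $T^kx$ multiplies
$D_i\widehat x$ by $z^k$, which does not change its norm. So the operator
$R_\lambda x:=\sum_iX_iD_i\widehat x$ satisfies
$$\|R_\lambda x\|^2\le n^2\gamma\|T^kx\|^2\quad(k\ge0),\qquad
\widehat{R_\lambda x}=\Delta_\lambda\widehat x,$$
where the last identity comes from \eqref{E:cramer}.

With $\theta_r=\sum u_jv_j\Delta_{\lambda_j}$ as in Corollary~\ref{C:glue}, put
$$x_r=\sum_ju_j(T)R_{\lambda_j}v_j(T)x.$$
By \eqref{E:row} and then \eqref{E:col}, for every $k\ge0$,
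$$\|x_r\|^2\le\beta^2M^2n^2\gamma\sum_j\|v_j(T)T^kx\|^2
\le\beta^4M^4n^2\gamma\,C(\delta)\|T^kx\|^2.$$
In particular the vectors $x_r$ are bounded. Since
$\widehat{x_r}=\theta_r\widehat x\to\widehat x$ pointwise and $E$ is complete,
$x_r\to x$ weakly. Thus $\|x\|\lesssim\|T^kx\|$, uniformly in $k$. By Sz.-Nagy's
observation, $T$ is an isometry for an equivalent Hilbert norm.

The unitary part in its Wold decomposition lies in $(T-\lambda)\HH$ for every
$\lambda\in\D$, so it vanishes by completeness. Hence $T$ is a shift for the new
norm, and it has an $H^\infty$ functional calculus. It remains to find its
multiplicity. For $\lambda\in\D$, the operator
$\Delta_0(T)-\Delta_0(\lambda)I$ has its range in $(T-\lambda)\HH$. Therefore
$\widehat{\Delta_0(T)x}=\Delta_0\widehat x$, and completeness gives
$R_0=\Delta_0(T)$. If $E(0)x=0$, then each $D_i\widehat x$ vanishes at the origin,
so $R_0x\in T\HH$. It follows that $\Delta_0(0)x\in T\HH$, and
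$\Delta_0(0)\ne0$. Thus $T\HH=\ker E(0)$, which has codimension $n$.
\end{proof}

For $n=1$ this gives a description of the Hardy space.

\begin{Corollary}
Let $\HH$ be a Hilbert space of analytic functions on $\D$ with reproducing kernel
$K$. If every function in $H^\infty$ is a multiplier of $\HH$ and
$K(\lambda,\lambda)\asymp(1-|\lambda|^2)^{-1}$, then $\HH=H^2$ with equivalent
norms.
\end{Corollary}

\begin{proof}
By the closed graph theorem, multiplication by $z$ is polynomially bounded on
$\HH$. Theorem~\ref{T:sim}, applied to point evaluation, gives an invertible module
map from $H^2$ onto $\HH$. This map is multiplication by its symbol $\psi$, so
$K(\lambda,\lambda)\asymp|\psi(\lambda)|^2(1-|\lambda|^2)^{-1}$. Hence $\psi$ is
invertible in $H^\infty$.
\end{proof}

\section{Projective modules and extensions of finite defect}

We now classify the projective modules. The next proposition shows that the shifts
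and the unitary operators are the only possible building blocks.

\begin{Proposition}\label{P:iso}
If $\HH$ is projective, then $T$ is similar to an isometry.
\end{Proposition}

\begin{proof}
Fix a nonzero $y\in\HH$ and apply \eqref{E:dom} to $T^*$ and $y$. We obtain a
measure $\mu$ and a contraction $Z:P^2(\mu)\to\HH$ with $Z1=y$ and
$ZS_\mu=T^*Z$, where $S_\mu$ is multiplication by $z$ on $P^2(\mu)$. Make
$P^2(\mu)$ a module by means of $S_\mu^*$, and $L^2(\mu)$ a module by means of
multiplication by $\overline z$. Then $Z^*$ is a module map, and so is the
orthogonal projection $Q$ of $L^2(\mu)$ onto $P^2(\mu)$. Hence there is a module
map $W:\HH\to L^2(\mu)$ with $QW=Z^*$.

Since $WT^kx=\overline z^{\,k}Wx$, we have, for all $x\in\HH$ and $k\ge0$,
$$|\langle x,y\rangle|=|\langle Wx,1\rangle_{L^2(\mu)}|
\le\mu(\T)^{1/2}\|Wx\|\le\mu(\T)^{1/2}\|W\|\,\|T^kx\|.$$
So the set of those $x$ for which $\|T^kx\|\le1$ for some $k$ is weakly bounded,
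and therefore bounded. This means that $\|x\|\lesssim\|T^kx\|$ uniformly in $k$,
and Sz.-Nagy's observation applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:proj}]
The module $H^2_n$ is projective for finite $n$, by Theorem~\ref{T:kernel} or by
Proposition~\ref{P:onto}. Unitary modules are projective by \cite{CCFW}, and the
proof is short. Let $J$ be a module map from a module with operator $T'$ onto one
with a unitary operator $U$, and let $L$ be a bounded linear right inverse of $J$.
A Banach limit of $(T')^kLU^{-k}$ in the weak operator topology is a right inverse
which is a module map. This proves (2) $\Rightarrow$ (1).

Conversely, let $\HH$ be projective. By Proposition~\ref{P:iso} and the Wold
decomposition, $T$ is similar to the direct sum of a unitary operator and a shift.
If the multiplicity were infinite, then the shift $S_\infty$ of countably infinite
multiplicity would be a direct summand, and hence projective. Pisier \cite{Pi}
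constructed a polynomially bounded operator
\begin{equation}\label{E:pisier}
\begin{pmatrix}S_\infty^*&\Gamma\\0&S_\infty\end{pmatrix}
\end{equation}
which is not similar to a contraction. The projection onto the second coordinate is
a surjective module map. A right inverse which is a module map would make
\eqref{E:pisier} similar to the contraction $S_\infty^*\oplus S_\infty$. So the
multiplicity is finite.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:defect}]
Write $\HH=\HH_0\oplus\HH_1$ and let $Q$ be the projection onto $\HH_1$. Let $V$,
acting on $\KK$, be the minimal isometric dilation of $T_1$. The projection $R$ of
$\KK$ onto $\HH_1$ is a module map, and $\dim\ker V^*$ is the rank of
$I-T_1T_1^*$ \cite[Chapter II]{SNF}. By Theorem~\ref{T:proj}, $\KK$ is projective.
So there is a module map $W:\KK\to\HH$ with $QW=R$. Then $(x,y)\mapsto x+Wy$ is a
module map from the contractive module $\HH_0\oplus\KK$ onto $\HH$. The quotient
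norm is an equivalent Hilbert norm on $\HH$ for which $T$ is a contraction.
\end{proof}

\section{Examples}

We check that the hypotheses of Theorem~\ref{T:kernel} cannot be relaxed, and that
some form of the corona theorem has to enter its proof.

\begin{Example}
Polynomial boundedness cannot be replaced by power boundedness. Foguel's operator
\cite{Fo,Ha} has the form $\left(\begin{smallmatrix}S^*&\Gamma\\0&S
\end{smallmatrix}\right)$. It is power bounded and is not similar to a contraction.
The projection onto the second coordinate therefore satisfies (2) but not (1).
\end{Example}

\begin{Example}
Both nontrivial implications fail for $n=\infty$. The operator \eqref{E:pisier}
shows that (2) does not imply (1). Treil \cite{Tr} constructed a bounded analytic
function $F$, with values in the operators on $\ell^2$, such that
$F(\lambda)F(\lambda)^*\ge\delta^2I$ on $\D$ for some $\delta>0$ and $F$ has no
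bounded analytic right inverse. Multiplication by $F$ satisfies (3). By the
commutant lifting theorem it does not satisfy (2).
\end{Example}

\begin{Example}
Let $f_1,f_2\in H^\infty$ and define $J:H^2_2\to H^2$ by
$J(h_1,h_2)=f_1h_1+f_2h_2$. Condition (3) says that $|f_1|^2+|f_2|^2$ is bounded
below on $\D$. Condition (1) says that $f_1g_1+f_2g_2=1$ for some
$g_1,g_2\in H^\infty$. So Theorem~\ref{T:kernel} contains Carleson's corona
theorem.
\end{Example}

\section{Final Remark}

Let $\HH$ have bound $M$, and let $J:\HH\to H^2_n$ be a module map under which
every $f$ has a preimage of norm at most $c\|f\|_2$. Apply Proposition~\ref{P:onto}
to the submodules $J^{-1}(H^2e_i)$, where $e_1,\dots,e_n$ is the standard basis of
$\C^n$, and add the resulting maps. This gives a right inverse which is a module
map of norm at most $\sqrt n\,\beta Mc$.

The factor $\sqrt n$ cannot be replaced by a constant. Otherwise, for the module
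defined by \eqref{E:pisier}, we could lift the coordinate projections of
$H^2_\infty$ onto $H^2_n$ with uniformly bounded norms. A weak cluster point of
these liftings would be a right inverse of the projection onto the second
coordinate, and we have seen that no such module map exists. We have not
determined the exact order of growth in $n$.

\end{document}
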